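\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{defns}[thm]{Definitions}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\ZZ{\mathbf{Z}}
\def\RR{\mathbf{R}}
\newcommand{\ro}{\varrho}
\newcommand{\ind}{\mathrel{\perp\!\!\!\perp}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\wh}{\widehat}
\newcommand{\ol}{\overline}

\title[Arithmeticity, Weyl groups, and measurable buildings]{Arithmeticity, Weyl groups,\\ and measurable buildings}
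\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bader, Furman and Shaker attached a generalized Weyl group to each measurable boundary of a group, and used it to prove superrigidity theorems. We show that in rank at least three this Weyl group can force the group itself to be arithmetic.

Let $\Gamma$ be any countable group. Suppose that the Weyl group of a $\Gamma$-boundary contains an irreducible simply laced Coxeter system of rank at least three, which satisfies a measurable form of the Bruhat decomposition. We prove that the boundary is a flag space over a locally compact ring, and that $\Gamma$ virtually has a large representation over a local field. Under a primitivity condition the boundary is the flag variety of a simple algebraic group, and $\Gamma$ is virtually an arithmetic lattice modulo an amenable normal subgroup. In positive characteristic the last conclusion requires that $\Gamma$ act on the field through a finite group. No linearity, topology or incidence geometry is assumed. The main step is a measurable counterpart of Tits' classification of spherical buildings in these types.
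\end{abstract}

\maketitle

\section{Introduction and Statement of the Main Results}

The superrigidity and arithmeticity theorems of Margulis \cite{Mar} concern lattices in semisimple groups of higher rank. Bader, Furman and Shaker \cite{BFS} proposed a way to see ``higher rank'' in an arbitrary group $\Gamma$. They take a measurable boundary $B$ of $\Gamma$ and consider the \emph{generalized Weyl group} $W_{\Gamma,B}$ of all $\Gamma$-equivariant automorphisms of $B\times B$. The guiding principle is that a complicated Weyl group makes $\Gamma$ rigid. It was applied in \cite{BFS} to actions on the circle, a subject which for lattices in real semisimple groups was later completed by Deroin and Hurtado \cite{DH}. Generalized Weyl groups have since been used for linear representations \cite{BF12,BF14}, for targets with hyperbolic features \cite{GHL,Der}, and for von Neumann algebras \cite{HI}.

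In these applications the Weyl group is imported from a geometry which is given in advance: an algebraic group, a direct product, or a Euclidean building. This leaves two basic questions about the theory. Are there other groups with a complicated Weyl group? Does the Weyl group account for arithmeticity, as it does for superrigidity? We address both questions for irreducible simply laced Coxeter groups of rank at least three. We shall see that the local field, the algebraic group and the lattice can all be recovered from the measure space.

\begin{defns}\label{D:main}
A \emph{Lebesgue space} is a standard Borel space with a measure class. Maps and identities are understood modulo null sets. A \emph{boundary} of a countable group $\Gamma$ is a Lebesgue $\Gamma$-space $B$ which is amenable in Zimmer's sense \cite{Zim}, and such that every measurable equivariant map from $B\times B$ to a separable unitary representation is constant. This is the notion of Burger and Monod \cite{BM}. Every countable group has a boundary, for instance the Poisson boundary of a symmetric generating random walk \cite{Kai}.

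Let $(W,S)$ be a finite Coxeter system. Suppose that $W$ acts on $B\times B$ preserving the measure class, and that its longest element $w_0$ acts as the flip. Put
\[
 x_w=p_1\circ w^{-1}:B\times B\to B\qquad(w\in W),
\]
so that $x_e$ and $x_{w_0}$ are the two projections. For $s\in S$ let $\pi_s:B\to B_s$ be the finest quotient with $\pi_s\circ x_s=\pi_s\circ x_e$. This is the quotient attached to $\langle s\rangle$ by the Galois correspondence of \cite{BFS}. We call $(W,S)$ a \emph{Bruhat system} if for every reduced expression $w_0=s_1\cdots s_d$ the map
\begin{equation}\label{e:Bruhat}
 (x_e,x_{s_1},x_{s_1s_2},\dots,x_{w_0}):\ B\times B\longrightarrow
 B\times_{B_{s_1}}B\times_{B_{s_2}}\cdots\times_{B_{s_d}}B
\end{equation}
is an isomorphism of Lebesgue spaces. The target carries the relatively independent measure class.

A Bruhat system contained in $W_{\Gamma,B}$ is \emph{primitive} if for no $s\in S$ is there a quotient strictly between $B$ and $B_s$ which is invariant under a finite index subgroup of $\Gamma$.
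\end{defns}

For a flag variety $B=G/P$ and the classical Weyl group, \eqref{e:Bruhat} is the Bott--Samelson parametrization of the open Bruhat cell. For a product of $r$ non-trivial boundaries, the flips of the factors form a Bruhat system of type $(A_1)^r$.

Let $G=\mathbf G(k)$, where $\mathbf G$ is an adjoint absolutely simple group over a local field $k$. We write $\wh G$ for the extension of $G$ by continuous field automorphisms (see \S\ref{SS:quotient}). The quotient $\wh G/G$ is a compact group of automorphisms of $k$, and it is finite in characteristic zero.

\begin{mthm}[Arithmeticity]\label{T:arith}
Let $\Gamma$ be a countable group and $B$ a $\Gamma$-boundary. Suppose that $W_{\Gamma,B}$ contains a primitive Bruhat system $(W,S)$ of type $A_r$, $D_r$ or $E_r$ with $r\ge3$.

Then there are a local field $k$ and an adjoint absolutely simple $k$-group $\mathbf G$ of $k$-rank $r$ such that:
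\begin{enumerate}
\item $B\cong G/P$, where $P$ is a minimal parabolic subgroup and $G/P$ has the Haar measure class, and $W$ acts as the classical Weyl group;
\item $\Gamma$ acts through a homomorphism $\ro:\Gamma\to\wh G$ with amenable kernel, and the closure of $\ro(\Gamma)$ has finite covolume;
\item if $k$ has characteristic zero, or more generally if $\Gamma$ has finite image in $\wh G/G$, then $\ro(\Gamma)\cap G$ is an arithmetic lattice in $G$.
\end{enumerate}
\end{mthm}

Conversely, every lattice in such a group $G$ satisfies the hypotheses with $B=G/P$. Primitivity follows in that case from Margulis' factor theorem \cite[Chapter IV]{Mar}. Thus, up to finite index, amenable kernels and the proviso in (3), Theorem~\ref{T:arith} characterizes these arithmetic lattices among all countable groups.

Without primitivity we still obtain a representation.

\begin{mthm}[Existence of a representation]\label{T:rep}
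Let $\Gamma$ be a countable group and $B$ a $\Gamma$-boundary. Suppose that $W_{\Gamma,B}$ contains a Bruhat system of type $A_r$, $D_r$ or $E_r$ with $r\ge3$.

Then there are a local field $k$, an adjoint absolutely simple $k$-group $\mathbf G$ of $k$-rank at least $r$, a finite index subgroup $\Gamma_0<\Gamma$, and a homomorphism $\Gamma_0\to\wh G$ whose image has closure of finite covolume. Moreover, $B$ has a non-trivial flag variety of $G$ as a $\Gamma_0$-equivariant quotient.
\end{mthm}

\begin{cor}\label{C:rf}
A finitely generated group as in Theorem~\ref{T:rep} has subgroups of arbitrarily large finite index. In particular it is not virtually simple.
\end{cor}

Both theorems rest on a classification in which no group $\Gamma$ appears. Call a Lebesgue space $B$, together with a Bruhat system acting on $B\times B$, a \emph{measurable building}. Its \emph{automorphisms} are the automorphisms of the Lebesgue space which preserve each quotient $\pi_s$. By \eqref{e:Bruhat} they commute with $W$. Call a locally compact second countable (l.c.s.c.) associative ring with identity \emph{admissible} if Haar almost every element is invertible.

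\begin{mthm}[Classification of measurable buildings]\label{T:Tits}
Every measurable building of type $A_r$, $D_r$ or $E_r$ with $r\ge3$ is isomorphic to the flag space $G_R/P_R$ of that type over an admissible ring $R$. In types $D$ and $E$ the ring is commutative. Every automorphism of the building is the product of an element of $G_R$ and a continuous automorphism of $R$.
\end{mthm}

The flag space is defined in \S\ref{SS:model}. As a Lebesgue space it is the group of $R$-points of a maximal unipotent subgroup, with its Haar measure class.

\begin{rem}
Theorem~\ref{T:Tits} is a counterpart of Tits' classification of spherical buildings of rank at least three \cite{Tits}, and of its topological versions by Burns and Spatzier \cite{BS1} and by Grundh\"ofer, Kramer, Van Maldeghem and Weiss \cite{GKVW}. In the same way, Theorem~\ref{T:arith} is an ergodic theoretic counterpart of the rank rigidity theorem \cite{Bal,BS2}. These results do not apply here, because the relative position of two chambers is not defined except almost everywhere. The answer is also different, since rings with zero divisors occur. The closest measurable statement known to us is in \cite{BF12}. It concerns measurable maps between two given buildings which commute with the Weyl group.

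Several ideas in the proof are borrowed. Section~\ref{S:three} follows the classical coordinatization of affine space by its translations. Carrying it out on generic configurations is in the spirit of Weil's group chunks and Hrushovski's group configuration (see \cite{Pil}). Section~\ref{S:class} proves a generic form of Tits' extension theorem \cite[4.1.2]{Tits}, using Lusztig's parametrization of unipotent groups \cite{Lus}. In Section~\ref{S:arith} we use weighted Busemann functions as in \cite{KLM}. The use of decay of matrix coefficients against subgroups of infinite covolume goes back to Corlette and to Quint \cite{Qui}.
\end{rem}

\subsection{Remarks on the hypotheses}
Some condition such as \eqref{e:Bruhat} is needed. If $B$ is a boundary of any infinite group and $Y$ is a weakly mixing probability preserving action, then $B\times Y^n$ is a boundary whose Weyl group contains $S_n$.

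Irreducibility is needed: the simple lattices of Burger and Mozes \cite{BMoz}, and their products, have Bruhat systems of type $(A_1)^r$. No analogue should be expected in rank two, in view of the non-linearity of exotic $\tilde A_2$-lattices \cite{BCL}. Primitivity is what reduces the ring to a division algebra. For example, $\SL_n(\ZZ[\sqrt2])$ has a Bruhat system of type $A_{n-1}$ with $R=\RR\times\RR$.

Two matters are left open. We do not treat the types of rank at least three which are not simply laced. We also do not prove that the finiteness assumption in Theorem~\ref{T:arith}(3) is automatic in positive characteristic.

\subsection*{Organization of the paper}
Section~\ref{S:buildings} develops residues and projections in measurable buildings. Section~\ref{S:three} constructs the ring in type $A_3$. Theorem~\ref{T:Tits} is proved in Section~\ref{S:class}. The group $\Gamma$ enters only in Section~\ref{S:arith}, where Theorems~\ref{T:arith} and~\ref{T:rep} are proved. A result on admissible rings is postponed to the Appendix.

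\section{Weyl Groups and Measurable Buildings}\label{S:buildings}

\subsection{Generic elements and independence}
A \emph{variable} is a measurable map from a Lebesgue space to a standard Borel space. Its \emph{law} is the image measure \emph{class}. Conditional laws are also taken as measure classes. In particular, almost every fibre of a quotient map is a Lebesgue space. A variable is \emph{generic} in a Lebesgue space $X$ if its law is the class of $X$.

We write $a\ind_c b$, and say that $a$ and $b$ are \emph{independent over} $c$, if the law of $a$ given $(b,c)$ is almost surely the law of $a$ given $c$. Equivalently, $(a,b,c)$ has the relatively independent law. We omit $c$ when it is constant. The following rules are immediate from disintegration.
\begin{itemize}
\item[(I1)] The relation is symmetric in $a$ and $b$. One has $a\ind_c(b,b')$ if and only if $a\ind_c b$ and $a\ind_{b,c}b'$.
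\item[(I2)] If $a\ind_c b$, the laws of $(a,c)$ and $(b,c)$ determine that of $(a,b,c)$.
\item[(I3)] If $a\ind_c b$, a variable which is a function of $(a,c)$ and also a function of $(b,c)$ is a function of $c$.
\end{itemize}

We shall use Mackey's theorem \cite[Theorem 7.1]{Mac}: a standard Borel group with a measure class invariant under right (or left) translations has a l.c.s.c.\ group topology which induces its Borel structure, and the class is the Haar class. We also use three standard facts about a l.c.s.c.\ abelian group $X$. A conull subgroup equals $X$. A Borel homomorphism from $X$ to a Polish group is continuous. A translation invariant measurable quotient of $X$ is the quotient by a closed subgroup.

\subsection{Residues and projections}
Let $B$ be a measurable building of type $(W,S)$. Its points are called \emph{chambers}, and the fibres of $\pi_s$ are the \emph{$s$-panels}. A generic element of an iterated fibre product as in \eqref{e:Bruhat} is a \emph{generic gallery}. For $v,w\in W$ we have
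\begin{equation}\label{e:shift}
 x_{vw}=x_w\circ v^{-1}=x_w(x_v,x_{vw_0}).
\end{equation}
So the families $(x_{vw})_w$ and $(x_w)_w$ have the same law. Consequently the chambers $x_{v_0},\dots,x_{v_j}$ along any minimal gallery of $W$ form a generic gallery. They have the \emph{Markov property}: the chambers before $x_{v_i}$ and those after it are independent over $x_{v_i}$.

For $J\subset S$ let $w_J$ be the longest element of $W_J=\langle J\rangle$. Let $\pi_J$ be the finest quotient of $B$ which factors through every $\pi_s$ with $s\in J$. Its fibres are the \emph{$J$-residues}. The variable $\pi_J(x_w)$ depends only on $wW_J$. We write $s^*=w_0sw_0$ and $J^*=w_0Jw_0$, and we put
\[
 \lambda_s=x_{sw_0}.
\]
Thus $\lambda_s(\xi,\eta)$ lies in the $s^*$-panel of $\eta$.

\begin{lem}\label{L:res}
Let $(\xi,\eta)$ be generic in $B\times B$, and let $J,K\subset S$.
\begin{enumerate}
\item Let $z$ be a variable on $B\times B$. Suppose that for each $s\in J$ it is a function of some $x_w$ with $\ell(sw)<\ell(w)$, and that for each $s\in K$ it is a function of some $x_w$ with $\ell(sw)>\ell(w)$. Then $z$ is a function of $(\pi_J\xi,\pi_{K^*}\eta)$.
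\item The chambers $x_e$ and $x_{w_J}$ are independent over their common $J$-residue, and they determine all $x_w$ with $w\in W_J$. In this way almost every $J$-residue is a measurable building of type $(W_J,J)$.
\item For almost every $\eta$ and almost every $J$-residue $\Delta$, the map $\xi\mapsto\zeta=x_{w_Jw_0}(\xi,\eta)$ is an isomorphism from $\Delta$ onto the $J^*$-residue $\Delta^*$ of $\eta$. For $s\in J$ and $t=(w_Jsw_J)^*$ it takes $s$-panels to $t$-panels, and $\lambda_s(\xi,\eta)$ equals $\lambda_t(\zeta,\eta)$ computed in $\Delta^*$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If $\ell(sw)<\ell(w)$, choose a reduced expression of $w_0$ which starts with $s$ and has $w$ as a prefix. Replace the first chamber $\xi$ of the corresponding gallery by a copy $\xi'$, independent of the gallery over $\pi_s\xi$. The new gallery is again generic, so $x_w(\xi',\eta)=x_w(\xi,\eta)$. Hence the map $\xi\mapsto z(\xi,\cdot)$, with values in a space of measurable functions, factors through every $\pi_s$ with $s\in J$. So $z$ is a function of $(\pi_J\xi,\eta)$. Since $x_w(\xi,\eta)=x_{w_0w}(\eta,\xi)$, the same argument shows that $z$ is a function of $(\xi,\pi_{K^*}\eta)$. Now apply (I3).

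(2) By (1), $x_{w_J}$ is a function of $(\pi_J\xi,\eta)$. This gives the independence. For $w\in W_J$, the Markov property gives $(x_e,x_w)\ind_{x_{w_J}}\eta$. As $x_w$ is a function of $(x_e,\eta)$, it is a function of $(x_e,x_{w_J})$. By \eqref{e:shift} the action of $W_J$ descends to the pair $(x_e,x_{w_J})$ and preserves its residue. The galleries from $x_e$ to $x_{w_J}$ are generic, which is \eqref{e:Bruhat} for the residue.

(3) By (1), $\zeta$ is a function of $(\xi,\pi_{J^*}\eta)$. So $(\zeta,\pi_J\xi)$ is independent of $\eta$ over $\pi_{J^*}\eta=\pi_{J^*}\zeta$. Put $\xi'=x_{w_J}$. The pair $(\xi',\zeta)$ is generic and $\pi_J\xi'=\pi_J\xi$, so $\zeta\ind\pi_J\xi$. It follows that, given $(\pi_J\xi,\eta)$, the chamber $\zeta$ is generic in $\Delta^*$.

We have $\xi=x_{w_J}(\xi',\zeta)$, which by (1) is a function of $(\pi_J\xi,\zeta)$. So our map is an isomorphism. Next, $\pi_s\xi$ is also a function of $x_s=x_{w_Js}(\xi',\zeta)$, and $\ell(t^*w_Js)>\ell(w_Js)$. By (1), $\pi_s\xi$ is a function of $(\pi_J\xi,\pi_t\zeta)$. Conversely, $\pi_t\zeta=\pi_t(x_{sw_Jw_0})$ is a function of $(\pi_s\xi,\eta)$. So panels correspond. The last assertion is the identity $(w_Jw_0)\,t\,w_{J^*}=sw_0$.
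\end{proof}

Two special cases will be used repeatedly. For almost every $\eta$, the map $\lambda_s(\cdot,\eta)$ is an isomorphism from almost every $s$-panel onto the $s^*$-panel of $\eta$, by (3). It is constant on $t$-panels for $t\ne s$, by (1).

\section{Peculiarities of rank three}\label{S:three}

In this section $B$ is a measurable building of type $A_3$. Thus $W=S_4$ and $s_i=(i\ i{+}1)$. Let $N_n(R)$ be the group of lower unitriangular $n\times n$ matrices over a ring $R$, and let $e_i(t)$ be the elementary matrix with $t$ in position $(i+1,i)$. Our goal is the following.

\begin{prop}\label{P:A3}
For almost every $\eta\in B$ there are an admissible ring $R$ and an isomorphism of Lebesgue spaces $B\cong N_4(R)$ with the following properties. The $s_i$-panels are the cosets $u\,e_i(R)$. The map $\lambda_{s_i}(\cdot,\eta)$ defines the same quotient as the matrix entry $(i+1,i)$.
\end{prop}

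\subsection{Points, lines and planes}
We call $\pi_{S\setminus\{s_i\}}(\xi)$, for $i=1,2,3$, the \emph{point}, the \emph{line} and the \emph{plane} of the chamber $\xi$. Phrases such as ``a generic point of the line $L$'' refer to conditional laws for a generic chamber.

For a proper non-empty $I\subset\{1,2,3,4\}$ with $i$ elements, put $V_I=\pi_{S\setminus\{s_i\}}(x_w)$, where $w\{1,\dots,i\}=I$. Let $V_\emptyset$ and $V_{1234}$ be constant. A family with the law of $(V_I)$ is a \emph{generic tetrahedron}. Its law is $S_4$-invariant. Reversing the Coxeter diagram exchanges points and planes, so every statement has a dual. We denote $x_w$ by the word $w(1)w(2)w(3)w(4)$.

\begin{lem}\label{L:tetra}
\begin{enumerate}
\item A chamber is determined by its point, line and plane. The quotient $\pi_{s_i}$ amounts to forgetting the $i$-th of these.
\item $V_{I\cap J}$ and $V_{I\cup J}$ are functions of $(V_I,V_J)$. We denote these functions by $\wedge$ and $\vee$.
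\item The four vertices $V_i$ are independent. So are the four faces.
\item The vertices $V_i$, $i\in I$, are independent over $V_I$. Dually, the faces containing $V_I$ are independent over $V_I$.
\end{enumerate}
\end{lem}

\begin{proof}
Recall that $\ell(s_iw)<\ell(w)$ exactly when $i+1$ precedes $i$ in the word of $w$.

(1) By Lemma~\ref{L:res}(1), the pair $(x_{s_1},x_{s_1w_0})$ is a function of $(\pi_{s_1}\xi,\pi_{s_3}\xi,\eta)$. This pair determines $\xi$. So $\xi$ is a function of $(\pi_{s_1}\xi,\pi_{s_3}\xi)$, and it remains to identify the panels.

The common $s_3$-panel of $1423$ and $1432$ is a function of $(V_1,V_4)$, by Lemma~\ref{L:res}(1). By Lemma~\ref{L:res}(2), the chamber $1423$ is independent of $V_4$ over $V_{14}$. Hence this panel is a function of $(V_1,V_{14})$. The case of $s_1$ is dual. Similarly, the common $s_2$-panel of $1342$ and $1432$ is a function of $(V_1,V_{34})$, and $1342$ is independent of $V_{34}$ over $V_{134}$. So this panel is a function of $(V_1,V_{134})$.

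(2) Lemma~\ref{L:res}(1) shows that $V_{14}$ is a function of $(V_1,V_4)$ and that $V_{134}$ is a function of $(V_1,V_{34})$. Up to symmetry and duality, only the pair $(V_{12},V_{23})$ remains. Consider the minimal gallery
\[
 1243,\quad 2143,\quad 2134,\quad 2314.
\]
Its first and third chambers are independent over $V_{12}$. With the Markov property this gives
\[
 (V_1,V_{124})\ind_{V_{12}}(V_2,V_{23},V_{123}).
\]
Since $V_2=V_{23}\wedge V_{124}$ and $V_{123}=V_1\vee V_{23}$, both are functions of $(V_{12},V_{23})$.

(3) Let $J=\{s_1,s_2\}$. The vertices $V_1,V_2,V_3$ are functions of $(x_e,x_{w_J})$. The vertex $V_4$ belongs to $\eta$, so it is independent of $x_e$ over $x_{w_J}$. It also belongs to $x_{w_Jw_0}$, so it is independent of $x_{w_J}$. Hence $V_4\ind(V_1,V_2,V_3)$. Now use symmetry and duality.

(4) Lemma~\ref{L:res}(2) gives $V_1\ind_{V_{12}}V_2$ and $V_3\ind_{V_{123}}V_{12}$. By (2) and (3), $(V_1,V_2)\ind_{V_{12}}(V_3,V_{123})$. So $V_3\ind_{V_{123}}(V_1,V_2)$, and symmetry finishes the proof.
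\end{proof}

Thus four independent generic points, or four independent generic planes, span a generic tetrahedron. We also need two facts about a generic plane $H$. In them, points and lines of $H$ are taken generic and independent over $H$.
\begin{itemize}
\item[(P1)] Given two lines of $H$, a third line meets them in independent generic points. Dually, given two points of $H$, a third point is joined to them by independent generic lines of $H$.
\item[(P2)] Given a point $q$ and a line $L$ of $H$, joining with $q$ is an isomorphism from the points of $L$ onto the lines of $H$ through $q$.
\end{itemize}
To see this, let $H=V_{123}$. Its three vertices are independent over $H$. So are its three sides, since they are cut out by the other three faces. Moreover $V_1\ind_{V_{12}}(V_2,V_3)$ by (3) and (4), and $V_{12}\ind_{V_1,H}V_{13}$ by (1). Conditioning the triangle on two sides, on two vertices, or on a side and the opposite vertex gives (P1) and (P2).

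\subsection{The group of translations}
Let $X$ be the Lebesgue space of points.

\begin{lem}\label{L:group}
For almost every plane $H$, the space $X$ can be identified with a l.c.s.c.\ abelian group, with its Haar class, in such a way that the following hold.
\begin{enumerate}
\item For almost every point $q$ and line $L$ of $H$, the maps $p\mapsto p\vee q$ and $p\mapsto p\vee L$ are the quotients by closed subgroups $X_q$ and $X_L$.
\item For independent generic points $q_1,q_2,q_3$ of $H$ we have topological direct sums $X=X_{q_1}\oplus X_{q_2}\oplus X_{q_3}$ and $X_{q_1\vee q_2}=X_{q_1}\oplus X_{q_2}$.
\item For almost every line $L$ of $H$, let $q$ be generic on $L$ and let $v$ be generic in $X_q$. Then $v$ is generic in $X_L$, and $q$ is a function of $v$.
\end{enumerate}
\end{lem}

\begin{proof}
{\bf Step 1:} \emph{A generic parallelepiped.}
Take a generic tetrahedron with base $H$, base vertices $q_1,q_2,q_3$ and apex $p$. Let $L_i$ be the side of the base opposite to $q_i$, and let $\Pi_i=p\vee L_i$. By Lemma~\ref{L:tetra}, given the base, the $\Pi_i$ are independent generic planes through the $L_i$. So
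\begin{equation}\label{e:coords}
 p\longmapsto(\Pi_1,\Pi_2,\Pi_3)
\end{equation}
identifies $X$ with a product of three Lebesgue spaces. In these coordinates the map $p\mapsto p\vee q_i$ forgets the $i$-th entry.

Given the base, choose an independent copy $(\Pi_1',\Pi_2',\Pi_3')$. For $I\subset\{1,2,3\}$, let $p^I$ be the point obtained from $p$ by replacing $\Pi_i$ with $\Pi_i'$ for $i\in I$. Each $p^I$ spans a generic tetrahedron with the base.

We claim that $H,p,p^1,p^2,p^3$ are independent. Given the original tetrahedron, the $p^i$ are independent generic points of the edges $p\vee q_i$, by Lemma~\ref{L:tetra}(3),(4). The $q_i$ are independent over $(H,p)$, so the $p^i$ are too. The pair $(p,p\vee q_i)$ is independent of $H$, since they lie in opposite chambers. Finally, two points which are independent on a generic line are independent, and they span that line. This proves the claim, and shows that $q_i=(p\vee p^i)\wedge H$.

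Two edges of the tetrahedron with apex $p^{12}$ are $p^1\vee q_2$ and $p^2\vee q_1$. Therefore
\[
 p^{12}=(p^1\vee q_2)\wedge(p^2\vee q_1)=:m(p^1,p,p^2).
\]
The function $m$ depends only on $H$, and it is symmetric in its outer arguments. By symmetry, $p^{ij}=m(p^i,p,p^j)$ for all $i\ne j$.

\smallskip
{\bf Step 2:} \emph{The Desargues identity $p^{23}=m(p^2,p^1,p^{13})$.}
Put $Z=(H,L_3,q_3,\Pi_3,\Pi_3')$. Given $Z$, the point $p$ is generic on $\Pi_3$. The plane $\Pi_3=(p\vee q_1)\vee(p\vee q_2)$ is also the face through $p,p^1,p^2$ of the generic tetrahedron spanned by $p,p^1,p^2,p^3$. So, given $(H,\Pi_3,p,p^3)$, the points $p^1,p^2$ are independent and generic on $\Pi_3$. As $Z$ is a function of $(H,\Pi_3,p,p^3)$, we conclude that $p,p^1,p^2$ are independent generic points of $\Pi_3$ given $Z$.

The points $p^3,p^{13},p^{23}$ are their images under the map $a\mapsto(a\vee q_3)\wedge\Pi_3'$, which depends only on $Z$. Hence $(H,p^1,p^2,p^{13},p^{23})$ has the same law as $(H,p,p^1,p^3,p^{13})$. The identity follows from $p^{13}=m(p^1,p,p^3)$.

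\smallskip
{\bf Step 3:} \emph{The group.}
Fix $H$ and put $\tau_{a,b}(x)=m(b,a,x)$. Exchanging $\Pi_1$ with $\Pi_1'$ shows that, for generic $(a,b)$, this is an automorphism of the Lebesgue space $X$ with inverse $\tau_{b,a}$. By Step 2 and the symmetry of $m$, generic $a,b,c,x$ satisfy
\begin{equation}\label{e:tau}
 \tau_{b,c}\tau_{a,b}=\tau_{a,c},\qquad \tau_{a,b}(x)=\tau_{a,x}(b),\qquad
 \tau_{x,\tau_{a,b}(x)}=\tau_{a,b}.
\end{equation}
Let $\kappa_a$ be the law of $b\mapsto\tau_{a,b}$ in the Polish group of automorphisms of $X$. The last two identities give $\kappa_a=\kappa_x$, so $\kappa_a$ is almost surely a fixed class $\kappa$. The first identity shows that $\kappa$ is concentrated on the Borel subgroup $\{g:\kappa g=\kappa\}$. By Mackey's theorem this subgroup is l.c.s.c., with Haar class $\kappa$.

For a typical $o\in X$, the map $b\mapsto\tau_{o,b}$ is injective by the second identity. It identifies $X$ with this group. Then \eqref{e:tau} gives $m(b,a,x)=ba^{-1}x$. Since $m$ is symmetric, the group is abelian. We write it additively.

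\smallskip
{\bf Step 4:} \emph{The subgroups.}
Given $q_1$, the pair $(p,p^1)$ is generic among pairs with the same image under $a\mapsto a\vee q_1$. The vector $p^2-p$ is generic and independent of $(q_1,p,p^1)$. It translates this pair to $(p^2,p^{12})$, and these two points again have the same image. So the quotient $a\mapsto a\vee q_1$ is invariant under almost every translation, hence under all translations. By \eqref{e:coords}, $a\mapsto a\vee L_3$ is the finest common quotient of $a\mapsto a\vee q_1$ and $a\mapsto a\vee q_2$. It is therefore invariant too. This proves (1).

Now \eqref{e:coords} is a continuous homomorphism $X\to\prod_iX/X_{L_i}$ which is an isomorphism of Lebesgue spaces. So it is an isomorphism of topological groups, and (2) follows.

For (3) we may take $L=L_3$, $q=q_1$ and $v=p^1-p$. By Step 2, given $L_3$ and $\Pi_3$, the points $p$ and $p^1$ are independent and generic in a coset of $X_{L_3}$. So $v$ is generic in $X_{L_3}$. Finally, $q_1$ is a function of $(p,v)$, and $p\ind(q_1,v)$. So $q_1$ is a function of $v$.
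\end{proof}

\subsection{The ring}
\begin{proof}[Proof of Proposition~\ref{P:A3}]
Fix a typical base $H,q_i,L_i$ as above, with $\eta=(q_3,L_1,H)$. Write $M_i=X_{q_i}$, so that $X=M_1\oplus M_2\oplus M_3$.

Let $i<j$, and let $q'$ be a generic point of the side $q_i\vee q_j$. By Lemma~\ref{L:group}(2), $X_{q'}$ is complementary to both summands of $M_i\oplus M_j$. So it is the graph of an isomorphism $\sigma:M_i\to M_j$, which we call the \emph{slope} of $q'$. Lemma~\ref{L:group}(3) says that
\begin{equation}\label{e:eval}
 \text{for almost every $x\in M_i$, the map $q'\mapsto\sigma x$ is an isomorphism onto $M_j$.}
\end{equation}

Let $(q,L)$ be a generic flag of $H$, independent of the base. Let $\alpha,\beta,\gamma,\delta$ be the slopes of the points
\[
 (q\vee q_3)\wedge L_3,\qquad (q\vee q_2)\wedge L_2,\qquad L\wedge L_2,\qquad L\wedge L_1 .
\]
By Lemma~\ref{L:group}(2),
\begin{equation}\label{e:graphs}
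 X_q=\{(x,\alpha x,\beta x)\},\qquad X_L=\{(x,y,\gamma x+\delta y)\},\qquad \beta=\gamma+\delta\alpha .
\end{equation}
The pair $(\alpha,\beta)$ determines $q$, and $(\gamma,\delta)$ determines $L$. By (P1) and (P2), the variables $\alpha,\gamma,\delta$ are independent, and so are $\alpha,\beta,\delta$. Each is the slope of a generic point on its side. In particular $\beta$ and $\gamma$ have the same law. Let $C$ be the Borel subgroup of $\Hom(M_1,M_3)$ consisting of the elements by which this law is translation invariant. Then \eqref{e:graphs} shows that $\delta\alpha\in C$ almost surely.

Fix $o\in M_1$ for which \eqref{e:eval} holds for both $\alpha$ and $\gamma$. Evaluation at $o$ is injective on $C$, since it is injective on a set which almost surely contains both $\gamma$ and $\gamma+c$, for any $c\in C$. Its image is a subgroup which contains the generic element $\delta\alpha o$. So evaluation is a bijection $C\to M_3$. Its inverse $j$ is a Borel homomorphism, hence continuous for the compact-open topology.

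Viewed as a function of $\gamma o\in M_3$, the variable $\gamma-j(\gamma o)$ is translation invariant. So it is a constant $\gamma_0$. Replace the coordinate $z\in M_3$ by $z-\gamma_0x$. This does not affect $\alpha$ or $\delta$, and now $\beta,\gamma\in C$ almost surely.

Use a typical pair of values of $(\alpha,\delta)$ to identify $M_1=M_2=M_3=M$. Then $C\subset\End(M)$ contains the identity. Almost surely it contains $\alpha$ and $\delta$, and by \eqref{e:eval} both are generic in $C\cong M$. (For $\delta$, evaluate at a point which is typical for all three sides.) So almost every product of two elements of $C$ lies in $C$. The identity
\[
 cc'=(c+\delta)(c'+\alpha)-(c+\delta)\alpha-\delta(c'+\alpha)+\delta\alpha
\]
shows that every product does. Thus $R=C$ is a ring. Give it the topology of $M$. Multiplication is continuous because $j$ is, and $M\cong R$ as a left module. Left multiplication by the generic element $\alpha$ is bijective, so $\alpha$ is a unit. Hence $R$ is admissible.

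A generic chamber $\xi$ is determined by its point $p=(x,y,z)\in R^3$ and by the flag $(q,L)$ which it cuts out on $H$. These two are independent and generic, by Lemma~\ref{L:tetra}. Send $\xi$ to
\[
 \begin{pmatrix}1&0&0&0\\ x&1&0&0\\ y&\alpha&1&0\\ z&\beta&\delta&1\end{pmatrix}\in N_4(R).
\]
The line of $\xi$ corresponds to $(q,p+X_q)$, and its plane to $(L,p+X_L)$. So \eqref{e:graphs} and Lemma~\ref{L:tetra}(1) identify the panels as required. The chambers $\lambda_{s_1},\lambda_{s_2},\lambda_{s_3}$ are $4312$, $4231$ and $3421$. They differ from $\eta$ in the plane $p\vee L_1$, the line $q\vee q_3$ and the point $L\wedge L_1$, respectively. These are equivalent to $x$, $\alpha$ and $\delta$.
\end{proof}

\section{Classification of measurable buildings}\label{S:class}

\subsection{Flag spaces over admissible rings}\label{SS:model}
Let $R$ be admissible. In type $A_r$ we work in $\GL_{r+1}(R)$. In types $D$ and $E$ we assume that $R$ is commutative and work in the $R$-points of the adjoint Chevalley group. Let $T$ be the diagonal subgroup, and let $N$ and $U$ be the lower and upper maximal unipotent subgroups. Let $e_s(t)\in N$ and $f_s(t)\in U$ be the simple root elements, and let $n_w$ represent $w\in W$. Put
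\[
 G_R=\langle N,T,U\rangle,\qquad P=P_R=TU.
\]
The \emph{flag space} is $G_R/P$, with the image of the Haar class of $N$ under the injection $v\mapsto vP$. Its $s$-panels are the cosets $v\,e_s(R)$. Write $N=e_s(R)N^s$, where $N^s$ is the product of the other root subgroups. We call $N\to N/N^s=R$ the \emph{$s$-coordinate}.

\begin{lem}\label{L:model}
\begin{enumerate}
\item $G_R$ preserves the measure class of the flag space.
\item For each reduced expression $w_0=s_1\cdots s_d$, the map
\[
 R^d\to N,\qquad (t_i)\mapsto e_{s_1}(t_1)\cdots e_{s_d}(t_d),
\]
is an isomorphism of Lebesgue spaces.
\item A generic gallery of this type has the form $(gn_{s_1\cdots s_i}P)_{i=0}^d$ with $g\in G_R$.
\end{enumerate}
\end{lem}

\begin{proof}
Multiplication by a unit preserves the Haar class of $R$. By Mackey's theorem this class is a Haar class on $R^\times$, so inversion preserves it. For a unit $t$, a $2\times2$ matrix computation gives
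\begin{equation}\label{e:rankone}
 n_se_s(t)=e_s(-t^{-1})\,b,\qquad e_s(t)=f_s(t^{-1})\,n_s\,b',\qquad b,b'\in Tf_s(R).
\end{equation}

(1) The groups $N$ and $T$ clearly preserve the class. For $v\in N^s$ we have $n_se_s(t)vP=e_s(-t^{-1})(bvb^{-1})P$, and $b$ normalizes $N^s$. So $n_s$ preserves the class. These elements generate $G_R$.

(2) Give the cell $C_w=Un_wP/P$ its $P$-invariant measure class. If $\ell(sw)>\ell(w)$, then $(t,c)\mapsto f_s(t)n_sc$ is a bijection $R\times C_w\to C_{sw}$ which respects the classes. By \eqref{e:rankone}, $(t,c)\mapsto e_s(t)c$ is an isomorphism of the same Lebesgue spaces. By induction our map is an isomorphism onto $C_{w_0}=n_{w_0}NP/P$. By (1) this is the flag space.

(3) Translating by $N$, we may assume that the gallery starts at $P$. By \eqref{e:rankone} its chambers can be written as $f_{s_1}(t_1')n_{s_1}\cdots f_{s_i}(t_i')n_{s_i}P$. Write the full product for $i=d$ as $u\,n_{s_1}\cdots n_{s_d}$ with $u\in U$. Since the expression is reduced, the $i$-th chamber is $un_{s_1\cdots s_i}P$.
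\end{proof}

Suppose that a measurable building has been identified with the flag space so that panels correspond. Then (3) and \eqref{e:Bruhat} force
\begin{equation}\label{e:classical}
 x_w(gP,gn_{w_0}P)=gn_wP .
\end{equation}
So $W$ acts in the classical way.

\subsection{Charts}
Let $B$ be a measurable building as in Theorem~\ref{T:Tits}. Fix a typical $\eta\in B$, and write $\lambda_s$ for $\lambda_s(\cdot,\eta)$.

\begin{defn}
Let $J=(s_1,\dots,s_j)$ be an ordered path in the Coxeter diagram, with $j=2$ or $3$. A \emph{chart} on $J$ over an admissible ring $R$ consists of isomorphisms $c_i$ from the $s_i^*$-panel of $\eta$ onto $R$, with the following property. Almost every $J$-residue has an isomorphism onto $N_{j+1}(R)$ which takes $s_i$-panels to the cosets $u\,e_i(R)$, and takes $c_i\circ\lambda_{s_i}$ to the entry $(i+1,i)$.
\end{defn}

By Lemma~\ref{L:res}(3), almost all $J$-residues, with their panels and the maps $\lambda_s$, are isomorphic to a single residue of $\eta$. So Proposition~\ref{P:A3} gives a chart on every ordered path with three nodes. It restricts to charts on the two edges.

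A chart remains a chart if we apply a ring isomorphism, add constants to the $c_i$, or replace $c_i$ by $a_{i+1}c_ia_i^{-1}$ for units $a_i$. If $(c_1,c_2)$ is a chart over $R$, then $(c_2,c_1)$ is a chart on the reversed edge over $R^{\rm op}$. Indeed, there is an isomorphism $N_3(R)\to N_3(R^{\rm op})$ which exchanges $e_1(t)$ and $e_2(t)$.

\begin{lem}[Uniqueness of charts]\label{L:unique}
Let $(c_1,c_2)$ and $(c_1',c_2')$ be charts on the same ordered edge, over $R$ and $R'$. Then there are an isomorphism of topological rings $\theta:R\to R'$ and units $a,b\in R'$ such that
\[
 c_1'=\theta(c_1)\,b+{\rm const},\qquad c_2'=a\,\theta(c_2)+{\rm const}.
\]
\end{lem}

\begin{proof}
Write $c_i'=h_i\circ c_i$. Denote the entries $(2,1),(3,2),(3,1)$ of a matrix in $N_3(R)$ by $x,y,z$. The two kinds of panels are the fibres of $(x,z)$ and of $(y,z-yx)$. The two charts give a panel preserving isomorphism $N_3(R)\to N_3(R')$. So there are measurable functions $\phi,\psi$ with
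\[
 h_2(y)h_1(x)=\phi(x,z)-\psi(y,z-yx)\qquad\text{almost everywhere.}
\]
Let $x_i,y_i$, with $i\in\ZZ/n$, be variables such that each pair $(x_i,y_i)$ and each pair $(x_{i+1},y_i)$ is generic. We claim that
\begin{equation}\label{e:polygon}
 \sum_i y_i(x_{i+1}-x_i)=0\quad\Longrightarrow\quad
 \sum_i h_2(y_i)\bigl(h_1(x_{i+1})-h_1(x_i)\bigr)=0 .
\end{equation}
Take $z_1$ generic and independent of the rest, and put $z_{i+1}=z_i+y_i(x_{i+1}-x_i)$. The $i$-th term on the right is then $\phi(x_{i+1},z_{i+1})-\phi(x_i,z_i)$, and the sum telescopes.

Apply \eqref{e:polygon} with $n=4$, $y_3=y_1$, $y_4=y_2$ and $x_4=x_1-x_2+x_3$, the remaining variables being independent. The element $h_2(y_1)-h_2(y_2)$ is generic, so it is a unit. We get
\[
 h_1(x_1-x_2+x_3)=h_1(x_1)-h_1(x_2)+h_1(x_3).
\]
So $h_1(\cdot+t)-h_1$ is a constant $F_1(t)$ for $t$ in a conull subgroup, hence for all $t$. It follows that $h_1=F_1+{\rm const}$, where $F_1$ is an isomorphism of additive topological groups. Exchanging the roles of $x$ and $y$ gives $h_2=F_2+{\rm const}$ in the same way.

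Now take $n=3$, and put $u=x_2-x_1$, $u'=x_2-x_3$, $v=y_1-y_3$ and $v'=y_2-y_3$. Let $x_1,x_2,x_3,y_1,y_3$ be independent, and define $y_2$ by $v'u'=vu$. Then \eqref{e:polygon} gives $F_2(v)F_1(u)=F_2(v')F_1(u')$. Fix a typical $u'$, and put $F(z)=F_2(zu'^{-1})F_1(u')$. This is an additive isomorphism, and by continuity
\[
 F_2(v)F_1(u)=F(vu)\qquad\text{for all }u,v\in R .
\]
Put $a=F_2(1)$ and $b=F_1(1)$. Then $aF_1=F=F_2b$, so $a$ and $b$ are units. The map $\theta=a^{-1}Fb^{-1}$ is multiplicative, and $F_1=\theta b$, $F_2=a\theta$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:Tits}}

{\bf Step 1:} \emph{A single ring.}
Let $(s,t,u)$ be a path. Every chart on $(s,t)$ extends to a chart on $(s,t,u)$ over the same ring: take any chart on $(s,t,u)$ and normalize it by Lemma~\ref{L:unique}.

The diagram is a tree. Orient it away from a leaf, and extend a chart from the first edge, one node at a time. We obtain a ring $R$ and maps $c_s$, $s\in S$, such that $(c_s,c_t)$ is a chart over $R$ for every oriented edge $(s,t)$.

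In types $D$ and $E$ there are two oriented edges $(t,u)$ and $(t,u')$. The chart $(c_u,c_t)$ over $R^{\rm op}$ extends to the path $(u,t,u')$. So the edge $(t,u')$ has a chart over $R$ and a chart over $R^{\rm op}$ with the same first map $c_t$. By Lemma~\ref{L:unique}, the identity map $R\to R^{\rm op}$ has the form $\theta(\cdot)b+{\rm const}$. Evaluating at $0$ and $1$ shows that it equals $\theta$. So $R$ is commutative.

\smallskip
{\bf Step 2:} \emph{The isomorphism.}
The map $(\pi_s,c_s\lambda_s)$ identifies $B$ with $B_s\times R$. Let $\xi\mapsto\xi\cdot r_s(a)$ be translation by $a\in R$ in the second factor. If $(s,t)$ is an oriented edge, then in almost every $\{s,t\}$-residue $r_s(a)$ and $r_t(a)$ are the right translations of $N_3(R)$ by $e_1(a)$ and $e_2(a)$. If $s$ and $t$ commute, then $(c_s\lambda_s,c_t\lambda_t)$ identifies almost every $\{s,t\}$-residue with $R^2$, by \eqref{e:Bruhat} for the residue. So $r_s$ and $r_t$ commute.

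Fix a typical $\xi_0\in B$ and a reduced expression $w_0=s_1\cdots s_d$. Define $\Psi:N\to B$ by
\[
 \Psi\bigl(e_{s_1}(t_1)\cdots e_{s_d}(t_d)\bigr)=\xi_0\cdot r_{s_1}(t_1)\cdots r_{s_d}(t_d).
\]
The partial products on the right form a generic gallery from $\xi_0$. So $\Psi$ is an isomorphism of Lebesgue spaces, by \eqref{e:Bruhat} and Lemma~\ref{L:model}(2).

It does not depend on the reduced expression. Indeed, any two expressions are related by braid moves. A move $sts\to tst$ changes three parameters by the almost everywhere defined isomorphism of $R^3$ given by
\[
 e_s(a)e_t(b)e_s(c)=e_t(a')e_s(b')e_t(c').
\]
This is an identity in a copy of $N_3(R)$, so it holds for $r_s$ and $r_t$ as well. Moves $st\to ts$ are handled in the same way.

Using an expression which ends with $s$, we get $\Psi(v\,e_s(a))=\Psi(v)\cdot r_s(a)$ almost everywhere. So $\Psi$ matches the $s$-panels, for every $s$. By \eqref{e:classical} it is the required isomorphism.

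\smallskip
{\bf Step 3:} \emph{Automorphisms.}
Identify $B$ with $G_R/P$. For $h\in G_R$ and $v\in N$, formula \eqref{e:classical} gives
\[
 \lambda_s(hvP,hn_{w_0}P)=hvn_{sw_0}P.
\]
As a function of $v$, this is equivalent to the $s$-coordinate.

Let $g$ be an automorphism of $B$. It commutes with the maps $x_w$. Take a typical $\eta$, and write $\eta=hn_{w_0}P$ and $g\eta=h'n_{w_0}P$. Then $g'=h'^{-1}gh$ is a panel preserving automorphism of $N$ which induces an automorphism $g_s$ of each $s$-coordinate.

Apply Lemma~\ref{L:unique} to the first edge. After composing $g'$ with an automorphism of $R$ and an element of $T$, the two maps $g_s$ on this edge are translations. If $(t,u)$ is a later edge and $g_t$ is a translation, then the lemma holds there with $\theta$ the identity. So $g_u(x)=ax+{\rm const}$ for a unit $a$. An element of $T$ removes $a$ without affecting the earlier nodes. Thus we may assume that all $g_s$ are translations.

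Now $g'(v\,e_s(t))=g'(v)e_s(t)$ almost everywhere, since both sides have the same $s$-panel and the same $s$-coordinate. The groups $e_s(R)$ generate $N$, so $g'(v)v^{-1}$ is constant. Hence $g'$ is a left translation by an element of $N$. \qed

\section{Arithmeticity}\label{S:arith}

Let $\Gamma$ and $B$ be as in Theorem~\ref{T:rep}. By Theorem~\ref{T:Tits} we have $B=G_R/P_R$, and $\Gamma$ acts through the group generated by $G_R$ and $\Aut(R)$. The ring $R$ is non-zero, because $W$ acts non-trivially.

\subsection{An algebraic quotient}\label{SS:quotient}
By Proposition~\ref{P:ring} in the Appendix, $R$ has a closed ideal $I$ with finite $\Aut(R)$-orbit such that $R/I\cong\Mat_m(D)$. Here $D$ is a central division algebra over a local field $k$. Let
\[
 q_I:B\longrightarrow \ol B=G_{R/I}/P_{R/I}
\]
be the reduction map. The automorphisms of $B$ permute the finitely many quotients $q_{\theta(I)}$, $\theta\in\Aut(R)$. So a finite index subgroup $\Gamma_0<\Gamma$ preserves $q_I$. Note that $B$ is also a $\Gamma_0$-boundary \cite{BM}.

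In type $A_r$, put $n=r+1$ and $G=\PGL_{nm}(D)$. Then $\ol B$ is the variety of flags $V_1\subset\dots\subset V_r$ in $D^{nm}$ with $\dim V_i=im$. In types $D$ and $E$ we have $m=1$ and $D=k$. There $G$ is the adjoint Chevalley group over $k$, and $\ol B$ is its full flag variety.

Let $\wh G$ be the l.c.s.c.\ group of transformations of $\ol B$ generated by $G$ and the continuous automorphisms of $D$. By the Skolem--Noether theorem, $\wh G/G$ is a closed subgroup of the profinite group $\Aut(k)$. The group $\Gamma_0$ acts on $\ol B$ through a homomorphism $\ro:\Gamma_0\to\wh G$. Let $H$ be the closure of its image. Let $G^+<G$ be the subgroup generated by the unipotent radicals of parabolic subgroups. It is closed, normal and cocompact in $\wh G$.

\subsection{A consequence of amenability}
Write $\ol B\times\ol B=\wh G/L$, where $L$ is the stabilizer of a pair of opposite flags. In type $A$, a generic $\omega\in B\times B$ gives a decomposition $D^{nm}=E_1(\omega)\oplus\dots\oplus E_n(\omega)$ into subspaces of dimension $m$.

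For a $D$-space $E$, let $Y(E)$ be the symmetric space or Bruhat--Tits building of $\PGL(E)$. The group $L$ acts on $Y=Y(D^m)^n$. If $m=1$, in any type, let $Y$ be a point.

\begin{lem}\label{L:section}
There is a measurable $\Gamma_0$-equivariant map $\sigma:B\times B\to\wh G\times_LY$ which lifts the map $B\times B\to\wh G/L$.
\end{lem}

\begin{proof}
We may assume that the type is $A$ and that $m\ge2$. We need an equivariant point of each $Y(E_i(\omega))$. Using $W$, it suffices to treat $E=E_2(\omega)$.

By amenability there is an equivariant family of probability measures $\mu_\xi$, $\xi\in B$, on the complete flags of $D^{nm}$ which refine $q_I(\xi)$. Let $\xi=x_e$, $\xi'=x_{s_1}$ and $\xi''=x_{s_2}$. The space $E$ is canonically isomorphic to each of
\[
 V_2(\xi)/V_1(\xi),\qquad V_1(\xi'),\qquad V_3(\xi'')/V_2(\xi'').
\]
Given $\omega$, sample independently from $\mu_\xi$, $\mu_{\xi'}$ and $\mu_{\xi''}$. This gives complete flags $F,F',F''$ in $E$. By the Markov property $\xi'\ind_\xi\xi''$. So $F,F',F''$, viewed in $V_2(\xi)/V_1(\xi)$, are independent over $\xi$.

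\smallskip
\emph{Claim. For almost every $\xi$ and every complete flag of $V_2(\xi)/V_1(\xi)$, both $F'$ and $F''$ are almost surely opposite to this flag.}

By duality it is enough to treat $F'$. Fix the $s_1$-panel, and hence $V_2$. Then $V_1(\xi)$ and $V_1(\xi')$ are independent generic $m$-dimensional subspaces of $V_2$. Fix $0<j<m$. Let $Z\subset V_1(\xi')$ be the $j$-dimensional member of the sampled flag, and let $\nu$ be its law. We must show, for almost every $V_1$, that $\nu\{Z:Z\cap V'\ne0\}=0$ for every $V'\supset V_1$ of codimension $j$ in $V_2$.

Extend scalars to $\bar k$ and apply Morita equivalence. This replaces $V_2$ by a $\bar k$-space $\mathcal V$, and multiplies all dimensions by the degree of $D$. Let $m'$ and $j'$ be the new values of $m$ and $j$. Sets of positive measure of subspaces $V_1$ become Zariski dense in the Grassmannian of $m'$-dimensional subspaces $\mathcal V_1\subset\mathcal V$.

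View $\nu$ on the projective space of $\bigwedge^{j'}\mathcal V$. Only countably many linear subspaces are minimal among those of positive measure, since two of them meet in a null set. The condition $Z\cap V'\ne0$ is the vanishing of a non-zero linear form which factors through $\bigwedge^{j'}(\mathcal V/\mathcal V_1)$. So if the claim fails, there is a subspace $\Lambda$ of positive $\nu$-measure such that
\[
 \text{(a)\quad the map }\Lambda\to\textstyle\bigwedge^{j'}(\mathcal V/\mathcal V_1)\text{ is not onto}
\]
for a set of $V_1$ of positive measure. Since $Z\subset V_1(\xi')$, we also have
\[
 \text{(b)}\quad \Lambda\cap\textstyle\bigwedge^{j'}\mathcal V_1\ne0
\]
for a set of $V_1$ of positive measure. Both conditions are Zariski closed, so both hold for all $\mathcal V_1$.

The subspaces $\Lambda$ of this dimension which satisfy (a) and (b) for all $\mathcal V_1$ form a closed $\GL(\mathcal V)$-invariant set. By Borel's fixed point theorem, we may assume that $\Lambda$ is invariant under the upper triangular group of a basis $v_1,\dots,v_{2m'}$. Then $\Lambda$ is spanned by exterior monomials, and it is stable under lowering their indices. Take $\mathcal V_1=\langle v_{m'+1},\dots,v_{2m'}\rangle$. By (b), $\Lambda$ contains a monomial in these vectors. So it contains all monomials of degree $j'$ in $v_1,\dots,v_{m'}$. This contradicts (a) and proves the claim.

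\smallskip
Thus, almost surely, $F$ and $F''$ are opposite, and $F'$ is opposite to every chamber of the apartment $\Sigma$ which they span. Identify a complete flag with the barycentre of its chamber at infinity of $Y(E)$, and let $b_F$ be its Busemann function. The asymptotic slope of $b_F$ in a direction $u$ is $-\cos\angle(u,F)$, where $\angle$ is the Tits angle (see \cite{KLM}).

For two opposite flags the sum of the slopes is non-negative, and it vanishes only on the apartment which they span. So the sum of the slopes of $b_F$, $b_{F'}$ and $b_{F''}$ is non-negative. If it vanishes at $u$, then all three slopes vanish and $u\in\Sigma$. But then $u$ lies in a chamber opposite to $F'$. Chambers have diameter less than $\pi/2$, so $\angle(u,F')>\pi/2$. This is a contradiction.

Average $b_F+b_{F'}+b_{F''}$ over the samples. We get a convex function on $Y(E)$, defined up to a constant, with positive slope in every direction. So it is proper and bounded below. The circumcentre of its set of minima is the required point.
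\end{proof}

\subsection{Finite covolume}
\begin{prop}\label{P:cofinite}
The subgroup $H$ has finite covolume in $\wh G$.
\end{prop}

\begin{proof}
Suppose not. Let $\pi$ be the quasi-regular representation of $\wh G$ on $L^2(H\backslash\wh G)$. It has no non-zero $G^+$-invariant vector, since averaging the associated finite measure over $\wh G/G^+$ would give a finite invariant measure. By the Howe--Moore theorem \cite{HM}, no unbounded subgroup of $G^+$ fixes a non-zero vector.

The simply connected split $k$-group of type $(W,S)$ maps to $G^+$ with finite kernel. In type $A$ this is $\SL_n(k)\subset\GL_n(\Mat_m(D))$. Let $K$ be its standard maximal compact subgroup. Choose $\varpi\in k$ with $0<|\varpi|<1$, and let $A$ be the group of elements $a_\mu=\mu(\varpi^2)$, where $\mu$ runs over the coroot lattice. We claim that any two $K$-invariant vectors satisfy
\begin{equation}\label{e:decay}
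 \sum_{a\in A}|\langle\pi(a)f,f'\rangle|<\infty .
\end{equation}
We recall the standard argument (compare \cite{Oh}). The subgroup $\SL_2(k)$ of any root $\alpha$ lies in a subgroup $\SL_2(k)\ltimes k^2$. The group $k^2$ has no invariant vectors, and $\SL_2(k)$ is transitive on its non-trivial characters, with amenable stabilizer. By the imprimitivity theorem, the restriction of $\pi$ to $\SL_2(k)$ is tempered. By \cite{CHH}, its coefficients at spherical unit vectors are bounded by the Harish-Chandra function $\Xi$. Now $a_\mu$ is the product of $\alpha^\vee(\varpi^{\langle\alpha,\mu\rangle})$ and an element which centralizes this $\SL_2(k)$. Hence
\[
 |\langle\pi(a_\mu)f,f'\rangle|\le\|f\|\,\|f'\|\,\min_\alpha\Xi\bigl(\alpha^\vee(\varpi^{\langle\alpha,\mu\rangle})\bigr).
\]
The right side decays exponentially in $\mu$. This proves \eqref{e:decay}.

Realize $\pi$ by right translations on functions with $f(hg)=\chi(h)f(g)$, where $\chi$ is the usual positive character of $H$ given by the modular functions. All Haar measures below are left invariant. For non-negative $\varphi\in C_c(\wh G)$, the function
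\[
 f_\varphi(g)=\int_H\varphi(h^{-1}g)\chi(h)\,dh
\]
is a vector of $\pi$. Every such $\varphi$ is dominated by a member of a fixed sequence of right $K$-invariant functions in $C_c(\wh G)$. So \eqref{e:decay} shows that, for almost every $g$, the sum $\sum_{a\in A}f_\varphi(ga)$ is finite for all $\varphi$.

The centre of $L\cap G$ contains $A$ as a cocompact subgroup, and $L$ acts properly on $Y$ modulo this centre. So for $y\in Y$ and compact $C\subset Y$, the set $\{l\in L:l^{-1}y\in C\}$ lies in $AC'$ for some compact $C'\subset L$. It follows that for almost every $g$ and every $y$,
\begin{equation}\label{e:finite}
 \int_Lf_\varphi(gl)\,1_C(l^{-1}y)\,dl<\infty .
\end{equation}

For $\omega\in B\times B$, write $\sigma(\omega)=[g,y]$ and put
\[
 \Phi_\omega(h)=\chi(h)\int_L\varphi(h^{-1}gl)\,1_C(l^{-1}y)\,dl\qquad(h\in H).
\]
This does not depend on the representative $(g,y)$. It is integrable on $H$ by \eqref{e:finite}. For $\gamma\in\Gamma_0$, the function $\Phi_{\gamma\omega}$ is a positive multiple of the left translate of $\Phi_\omega$ by $\ro(\gamma)$. For $\varphi$ and $C$ large enough, $\Phi_\omega\ne0$ on a set of positive measure. This set is invariant, hence conull. So
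\[
 \omega\longmapsto\bigl(\Phi_\omega/\|\Phi_\omega\|_1\bigr)^{1/2}
\]
is an equivariant map from $B\times B$ to the unit sphere of $L^2(H)$. It must be constant, so $H$ is compact.

But then $\Gamma_0$ preserves a continuous metric on $\ol B$. This metric is a non-constant invariant function on $B\times B$, which is impossible.
\end{proof}

\subsection{Proofs of the main results}
Theorem~\ref{T:rep} follows from \S\ref{SS:quotient} and Proposition~\ref{P:cofinite}.

\begin{proof}[Proof of Corollary~\ref{C:rf}]
If $\Gamma_0$ has infinite image in the profinite group $\Aut(k)$, we are done. Otherwise a finite index subgroup of $\Gamma$ has infinite image in $G$. This image is finitely generated and linear, so it is residually finite by Malcev's theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:arith}]
The quotient $(q_I,\pi_s)$ lies between $B$ and $B_s$ and is $\Gamma_0$-invariant. On an $s$-panel it is the map $R\to R/I$. Since $I\ne R$, primitivity gives $I=0$. So $B=\ol B$, and we may take $\Gamma_0=\Gamma$.

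Define $y:\wh G\to Y$ by $\sigma(gL)=[g,y(g)]$. This map is left invariant under $\ro(\Gamma)$, hence under $H$. It satisfies $y(gl)=l^{-1}y(g)$ for $l\in L$. In particular it is an $A$-invariant map on the finite measure space $H\backslash\wh G$. By the Howe--Moore theorem it is $G^+$-invariant. So its values are fixed by $L\cap G^+$. If $m\ge2$, this group has no fixed point in $Y$. Hence $m=1$, and $B=G/P$ with $P$ a minimal parabolic subgroup. Together with \eqref{e:classical} this proves (1).

The kernel of $\ro$ acts on $B$ trivially and amenably, so it is amenable. With Proposition~\ref{P:cofinite} this proves (2).

In case (3), the group $\Gamma_1=\ro(\Gamma)\cap G$ has finite index in $\ro(\Gamma)$. Its closure has finite covolume in $G$, so $\Gamma_1$ is Zariski dense by the Borel density theorem \cite[Chapter II, \S4]{Mar}. It acts amenably on $G/P$. We now use a theorem of Breuillard and Gelander \cite{BG}, due to Zimmer for real groups. It says that a countable subgroup of a closed linear group $G$ over a local field, which acts amenably on $G/P$ for a closed amenable $P<G$, has a relatively open solvable subgroup.

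Among the Zariski closures of the relatively open subgroups of $\Gamma_1$ there is a least one. It is solvable and is normalized by $\Gamma_1$, so it is trivial. Thus $\Gamma_1$ is discrete, and it is a lattice in $G$. Since $r\ge3$, it is arithmetic by the theorems of Margulis \cite[Chapter IX]{Mar} and Venkataramana \cite{Ven}.
\end{proof}

\section{Appendix}

\subsection{Simple quotients of admissible rings}
We use two facts from \cite[Chapter I]{Weil}. A non-discrete locally compact division ring is finite dimensional over its centre, which is a local field. A locally compact vector space over such a ring is finite dimensional. The \emph{modulus} of an automorphism of a locally compact abelian group is the factor by which it scales Haar measure. It is multiplicative in extensions.

\begin{prop}\label{P:ring}
Let $R\ne0$ be an admissible ring. Then $R$ has a closed ideal $I$, with finite orbit under the continuous automorphisms of $R$, such that $R/I\cong\Mat_m(D)$ for a non-discrete locally compact division ring $D$.
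\end{prop}

\begin{proof}
Every non-empty open subset of $R$ contains a unit. In particular $R$ is not discrete.

Suppose first that $R$ is connected. Its maximal compact additive subgroup $C$ is an ideal. For a character $\chi$ of $C$, the set $\{r:\chi(rC)=1\}$ is open, so it contains a unit. Hence $\chi=1$, and $C=0$. So $R$ is a finite dimensional real algebra. It has finitely many maximal ideals, and any of them will do.

Otherwise, divide by the identity component, which is an ideal invariant under all continuous automorphisms. So assume that $R$ is totally disconnected. Let $C$ be a compact open additive subgroup. Then $O=\{r:rC\subset C\}$ is an open subring. It is compact, because $C$ contains a unit.

\smallskip
{\bf Step 1:} \emph{A corner of finite length.}
Choose a unit $u$ of $R$ in a proper open ideal of the profinite ring $O$. The powers $u^{n!}$ converge to an idempotent $1-f$, where $f\ne0$ commutes with $u$ and $(fu)^n\to0$. Put $R'=fRf$, $O'=fOf$ and $t=fu$. Then $t$ is a unit of $R'$.

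Let $J_1\subsetneq J_2$ be closed left ideals of $R'$. Left multiplication by $t$ is a contracting automorphism of $J_2/J_1$, so this group is not discrete. The image of $O'\cap J_2$ is a compact open subgroup, which $t$ maps properly into itself. So $t$ has modulus at most $1/2$ on $J_2/J_1$. Therefore chains of closed left ideals of $R'$ have bounded length.

The quotient of $O'$ by its Jacobson radical is a product of finite simple rings. The element $t$ is nilpotent in each factor, and $tO'$ has finite index in $O'$. So there are finitely many factors, and the radical is open. Hence the units of $R'$ form an open set, and the maximal left ideals of $R'$ are closed.

\smallskip
{\bf Step 2:} \emph{A simple quotient.}
Let $J$ be a maximal left ideal of $R'$, and put
\[
 D=\{x\in R':Jx\subset J\}/J .
\]
This is the endomorphism ring of the simple module $R'/J$, acting on the right. So it is a locally compact division ring. The module $R'/J$ is finite dimensional over $D$. Otherwise, by Jacobson's density theorem, annihilators of finite sets would form an infinite chain of closed left ideals. Since $R'/J$ is not discrete, it is uncountable. So $D$ is not discrete.

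Put $J'=\{x\in Rf:fRx\subset J\}$ and $M=Rf/J'$. The submodule $J'$ is closed, and $J'\cap R'=J$. If $x\in Rf\setminus J'$, then $f\in J+fRx$. So $M$ is a simple $R$-module. The ring $D$ acts continuously on $M$ by right multiplication. It gives all endomorphisms of $M$, since the image of $f$ under an endomorphism lies in $fM=R'/J$ and is annihilated by $J$. As $M$ is locally compact, it is finite dimensional over $D$. By the density theorem, the continuous homomorphism $R\to\End_D(M)=\Mat_m(D)$ is onto. Let $I$ be its kernel.

\smallskip
{\bf Step 3:} \emph{The orbit of $I$ is finite.}
Suppose that $I_1,I_2,\dots$ are distinct ideals in this orbit. Let $O_j$ be the image of $O$ in $R/I_j\cong\Mat_m(D)$. It is a compact open subring.

Let $r\in O$ be a unit of $R$. Left multiplication by $r$ has modulus at most $1$ on every closed ideal and on every $R/I_j$. On $R/I_j$ the modulus is at most $1/2$, unless $r$ is invertible in $O_j$. The ring $R$ maps onto every finite product of the $R/I_j$, and $r$ has positive modulus on $R$. So $r$ is invertible in $O_j$ for all but finitely many $j$.

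On the other hand, let $k$ be the centre of $D$, and let $\varpi$ be a uniformizer of $k$. Under left multiplication, $O_j$ preserves a lattice $\Lambda_j$ in the $k$-space $\Mat_m(D)$. The elements which annihilate $\Lambda_j/\varpi\Lambda_j$ form a proper ideal of $O_j$, of index bounded independently of $j$. So the sets
\[
 \{r\in O: r\text{ is not invertible in }O_j\}
\]
have Haar measure bounded away from zero. By Fatou's lemma, a set of positive measure of elements $r\in O$ lies in infinitely many of them. These elements are not units of $R$, which contradicts admissibility.
\end{proof}

\end{document}
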